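\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{mathtools,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\val{val}
\DeclareMathOperator\dv{div}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\olog}{\omega_{\log}}
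\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Jucys covers and Chern numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sort the factorisations counted by a double Hurwitz number according to their ascent set, and prove that each class is counted by a single Chern number on a logarithmic blow-up of the moduli space of curves. This gives an ELSV-type formula for all weighted double Hurwitz numbers, in every genus, in terms of one vector bundle and the tropical branch points. In particular, monotone double Hurwitz numbers are, up to sign, Euler numbers of a bundle of meromorphic quadratic differentials. We also obtain a correspondence theorem for the tropical Jucys covers of Hahn and Lewanski.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Double Hurwitz numbers count covers of the Riemann sphere with prescribed profiles $\mu$ and $\nu$ over $0$ and $\infty$, or equivalently factorisations into transpositions. Requiring the transpositions to be ordered leads to the \textit{monotone} and \textit{strictly monotone} numbers. The former are the coefficients of the genus expansion of the Harish-Chandra-Itzykson-Zuber integral \cite{GGN}, and the latter count dessins d'enfant. Both are instances of \textit{weighted} Hurwitz numbers \cite{GH}, which are indexed by symmetric functions of the Jucys-Murphy elements. Hahn and Lewanski \cite{HL} expressed them as counts of tropical covers whose vertices carry Gromov-Witten invariants. Their derivation takes place in the Fock space, and it invites the question of which global geometry these tropical covers compute.\par
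The prototype for an answer is the ELSV formula \cite{ELSV}, which writes single Hurwitz numbers as integrals over the moduli space of curves. There are analogues for single monotone numbers \cite{ALS} and for families of double numbers in which one profile is summed against parameters \cite{BDKLM,ABDKS}. Closer to this paper are two works in which both profiles sit at marked points. Cavalieri, Markwig and Ranganathan \cite{CMR} proved that the classical double Hurwitz number is the intersection of the logarithmic double ramification cycle with a polynomial in the tropical branch points. Much earlier, Mukhi and Vafa \cite{MV}, following Witten \cite{Wi}, proposed that the amplitudes of the $c=1$ string at the self-dual radius are Euler numbers of a bundle of meromorphic quadratic differentials, and checked special cases. These amplitudes, computed in \cite{DMP}, are strictly monotone double Hurwitz numbers up to normalisation. Physical arguments that they localise on Belyi curves are given in \cite{GM}.\par
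We prove one formula that covers the classical, the monotone and the strictly monotone numbers, and everything in between. Let $n=\ell(\mu)+\ell(\nu)$ and $r=2g-2+n$. On a blow-up $B$ of $\Mbar_{g,n}$ we consider a vector bundle $W$ of rank $3g-3+n$, dual to a bundle of quadratic differentials, and line bundles $L_1,\dots,L_r$ that record the tropical branch points. For $T\subset\{1,\dots,r-1\}$, let $h^T_{g;\mu,\nu}$ count the factorisations with ascent set $T$. We show that
\begin{equation*}
h^T_{g;\mu,\nu}=(-1)^{|T|}\int_B c_{3g-3+n}\Big(W-L_1+\sum_{i\in T}(L_i-L_{i+1})\Big).
\end{equation*}
Every weighted double Hurwitz number is a linear combination of the $h^T$. For the full set $T$ the formula gives the monotone number as the Euler number of $W\otimes L_r^{-1}$, up to sign. The empty set gives the identity predicted in \cite{MV}, and the sum over all $T$ gives a formula of the shape found in \cite{CMR}. No virtual class appears, and contracted components contribute nothing, in contrast with the completed cycles of \cite{OP}.\par
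The proof constructs a continuous map from a sum of the $L_j$ to $W$, whose degeneracy locus consists of covers with prescribed branch multiplicities. The blow-up comes from the work of Holmes, Molcho, Pandharipande, Pixton and Schmitt \cite{HMPPS}. The idea of studying moduli spaces through the zeros of a non-holomorphic family of differentials goes back to Giddings-Wolpert \cite{GW} and Grushevsky-Krichever \cite{GK}.

\subsection{Structure of the paper}
Section \ref{sec:pre} defines the Hurwitz numbers, the space $B$ and its bundles. Section \ref{sec:loc} contains the geometric argument, which counts covers by a Thom-Porteous class. The main theorem is stated and proved in section \ref{sec:elsv}, and checked there on two examples. Section \ref{sec:trop} applies it to tropical Jucys covers.

\section{Preliminaries}
\label{sec:pre}
We fix a genus $g\ge0$ and two partitions $\mu,\nu$ of $d>0$, and put
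\begin{equation*}
(x_1,\dots,x_n)=(\mu_1,\mu_2,\dots,-\nu_1,-\nu_2,\dots),\qquad r=2g-2+n,\qquad N=3g-3+n.
\end{equation*}
We assume $r\ge1$, which excludes only the cover $z\mapsto z^d$. Stacks are taken over $\C$ with the analytic topology, local arguments are made in orbifold charts, and cohomology has rational coefficients.

\subsection{Hurwitz numbers with prescribed ascents}
\begin{definition}
A \textit{factorisation} consists of a permutation $\sigma\in S_d$ of cycle type $\mu$ and transpositions $(a_1\,b_1),\dots,(a_r\,b_r)$ with $a_i<b_i$, which together generate a transitive subgroup, and such that $(a_r\,b_r)\cdots(a_1\,b_1)\sigma$ has cycle type $\nu$. Its \textit{ascent set} is $\{i: b_i\le b_{i+1}\}$. For $T\subset\{1,\dots,r-1\}$ we set
\begin{equation*}
h^T_{g;\mu,\nu}=\frac{|\Aut(\mu)||\Aut(\nu)|}{d!}\,\#\{\text{factorisations with ascent set }T\}.
\end{equation*}
\end{definition}
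The full set $T$ gives the connected monotone number $h^{\le}_{g;\mu,\nu}$, normalised as in \cite{HL}. The sum over all $T$ is the classical double Hurwitz number.

A subset $I=\{i_1<\dots<i_s\}\subset\{1,\dots,r-1\}$ cuts $\{1,\dots,r\}$ into \textit{blocks}
\begin{equation*}
J_m=\{i_m+1,\dots,i_{m+1}\},\qquad r_m=|J_m|,\qquad m=0,\dots,s,
\end{equation*}
where $i_0=0$ and $i_{s+1}=r$. Consider a smooth connected marked curve $(C,p_1,\dots,p_n)$ of genus $g$ with a meromorphic function $f$ such that $\dv f=\sum x_ip_i$. Its branch divisor in $\C^*$ has degree $r$. Let $H_I$ be the number of such covers, weighted by $1/|\Aut|$, with branch divisor $\sum_m r_m[y_m]$ for fixed distinct points $y_0,\dots,y_s\in\C^*$. It does not depend on these points.

\begin{lemma}\label{lem:jucys}
We have $H_I=\sum_{T\subset I}h^T_{g;\mu,\nu}$.
\end{lemma}
\begin{proof}
The ascent set lies in $I$ exactly when the $b_i$ decrease strictly along each block. By Jucys' theorem \cite{J}, multiplication is a bijection from strictly decreasing sequences of $k$ transpositions to permutations with $d-k$ cycles. The orbits of such a sequence are the cycles of its product. Multiplying out each block therefore gives the monodromy representations of the covers counted by $H_I$.
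\end{proof}
The same bijection holds for strictly increasing sequences, so $h^\emptyset_{g;\mu,\nu}$ is the strictly monotone number $h^<_{g;\mu,\nu}$. More generally, let $h$ be the linear form on symmetric functions of degree $r$ defined on products of elementary symmetric functions by
\begin{equation}\label{eq:hF}
h(e_{r_0}\cdots e_{r_s})=H_I.
\end{equation}
If $F$ is the degree $r$ part of $\prod_bG(X_b)$ for a power series $G$ with $G(0)=1$, then $h(F)$ is the connected double Hurwitz number with weight $G$ \cite{GH}.

\subsection{Models of the moduli space}
A \textit{quasi-stable} curve is obtained from a stable curve by inserting one unmarked projective line at some of the nodes. We write $\olog=\omega(p_1+\dots+p_n)$. It has positive degree on stable components and is trivial on the inserted lines. For a union $Y$ of components, $Y^c$ denotes the union of the other ones.

\begin{definition}\label{def:model}
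A \textit{model} consists of a smooth proper Deligne-Mumford stack $B$, a family $\pi:\CC\to B$ of quasi-stable curves of type $(g,n)$, and an invertible subsheaf $\LL$ of the sheaf of meromorphic functions on $\CC$. The induced map $B\to\Mbar_{g,n}$ must be birational and an isomorphism over $\M_{g,n}$, and $\LL=\OO(-\sum x_ip_i)$ over $\M_{g,n}$. For every $t\in B$, with fibre $C=\bigcup_vC_v$, we require:
\begin{itemize}
\item[\textit{i).}] There are meromorphic germs $\tau_v$ at $t$, and an integer $w_\beta$ for each branch $\beta$ of each node, with opposite values on the two branches of a node, such that $\LL$ is generated by
\begin{align*}
&\tau_v&&\text{at the smooth unmarked points of }C_v,\\
&\tau_vz^{x_i}&&\text{at a marking }p_i=\{z=0\}\text{ on }C_v,\\
&\tau_vz^{w_\beta}&&\text{at a node }zz'=\delta,\text{ where }z\text{ is a coordinate on the branch }\beta\subset C_v.
\end{align*}
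\item[\textit{ii).}] For any $v,v'$, one of $\tau_v/\tau_{v'}$ and $\tau_{v'}/\tau_v$ is holomorphic at $t$.
\item[\textit{iii).}] $\LL$ has degree one on each unstable component, and $|\deg\LL|_Y|\le\frac12|Y\cap Y^c|$ for all $Y$.
\end{itemize}
\end{definition}

\begin{proposition}
Models exist.
\end{proposition}
\begin{proof}
We use the resolution of the Abel-Jacobi section in \cite{HMPPS}, see also \cite{AP}. For every nondegenerate stability condition $\vartheta$ of degree zero, it provides a logarithmic modification of $\Mbar_{g,n}$, a quasi-stable curve over it, and a piecewise linear function $\alpha$ on this curve, such that $\LL=\OO(-\sum x_ip_i)\otimes\OO(\alpha)$ has degree one on unstable components and is $\vartheta$-stable. In particular $|\deg\LL|_Y-\vartheta(Y)|\le\frac12|Y\cap Y^c|$.

Since $n\ge1$, nondegenerate conditions exist arbitrarily close to zero \cite{KP}. Taking $|\vartheta(Y)|<\frac12$ for all $Y$ gives \textit{iii)}, because degrees are integers. Condition \textit{i)} is the description of $\OO(\alpha)$ by local monomials. Finally, subdivide each cone of the base along the hyperplanes $\alpha(v)=\alpha(v')$ to obtain \textit{ii)}, and subdivide further to make the base smooth.
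\end{proof}

We fix any model for the rest of the paper and put $\NN=\olog^{-1}\otimes\LL$.

\begin{lemma}\label{lem:vanish}
On every fibre $C$, a non-zero section of $\LL|_C$ vanishes nowhere, and $H^0(C,\NN)=0$.
\end{lemma}
\begin{proof}
Take a non-zero section of either bundle, and let $Y$ be the union of the components on which it is not identically zero. It vanishes on $Y\cap Y^c$, so the bundle has degree at least $|Y\cap Y^c|$ on $Y$. By \textit{iii)} this degree is at most $\frac12|Y\cap Y^c|$. Hence $Y=C$. We conclude from $\deg\LL=0$ and $\deg\NN=-r<0$.
\end{proof}

\begin{definition}
We set $W=R^1\pi_*\NN$.
\end{definition}
By lemma \ref{lem:vanish} and Riemann-Roch, $W$ is a vector bundle of rank $g-1+r=N$. Its fibre at a smooth curve is dual to the space of quadratic differentials $H^0\big(C,\omega^{2}(\sum(1+x_i)p_i)\big)$.

\subsection{Tropical branch points}
If the branch $\beta\subset C_v$ meets $C_{v'}$ in the node $zz'=\delta$, comparing the two generators in \textit{i)} gives
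\begin{equation}\label{eq:node}
\tau_{v'}=\text{unit}\cdot\delta^{w_\beta}\,\tau_v.
\end{equation}
Along a one-parameter smoothing, the valuations of the $\tau_v$ thus define a piecewise linear function with slopes $w_\beta$ on the dual graph. When $\LL$ has degree zero on all components, this function is a tropical cover of the line.

Two components are \textit{on the same level} if $\tau_v/\tau_{v'}$ is a unit at $t$. A node is \textit{horizontal} if $w_\beta=0$ and \textit{vertical} otherwise. By \eqref{eq:node}, the vertical nodes are exactly those joining different levels.

Repeat each $\tau_v$ exactly $\deg\olog|_{C_v}$ times, and arrange the resulting list as $\tau_1,\dots,\tau_r$ so that every $\tau_i/\tau_{i+1}$ is holomorphic. This list remains valid at nearby points. Indeed, when a node is smoothed, its parameter $\delta$ becomes a unit and the degrees of $\olog$ add. The following objects are therefore globally defined.

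\begin{definition}
The \textit{$j$-th branch line bundle} is the fractional ideal $L_j=\tau_j\OO_B$. The \textit{$i$-th branch divisor} $D_i$ is the zero locus of the inclusion $L_i\subset L_{i+1}$. We write $\ell_j=c_1(L_j)$, so that $D_i=\ell_{i+1}-\ell_i$ in cohomology.
\end{definition}
Over $\M_{g,n}$ we have $L_j=\OO$ for all $j$.

\section{Localisation}
\label{sec:loc}
In this section we express $H_I$ as a Thom-Porteous class on the intersection of the divisors $D_i$, $i\in I$. We do so by writing down a continuous section and counting its zeros.

\subsection{A continuous family of differentials}
Let $\DR\subset B$ be the closed locus where $\LL|_C$ has a non-zero section $\xi$, and let $\HH=\DR\cap\M_{g,n}$. By lemma \ref{lem:vanish}, $\xi$ is a trivialisation, unique up to a scalar, and by \textit{iii)} the curve $C$ is stable. The function $f_v=\xi/\tau_v$ on $C_v$ has order $x_i$ at $p_i$, order $w_\beta$ at $\beta$, and no other zeros or poles. Hence the forms $df_v/f_v$ glue to a section $d\log\xi$ of $\olog$ on $C$. By Grauert's theorem, $\xi$ can locally be chosen holomorphically on the reduced locus $\DR$, so $d\log\xi$ varies continuously.

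\begin{lemma}\label{lem:eta}
There is a continuous section $\eta$ of the vector bundle $\pi_*\olog$ on $B$ such that, on every fibre,
\begin{equation}\label{eq:res}
\Res_{p_i}\eta=x_i\quad\text{for all }i,\qquad\quad|\Res_\beta\eta-w_\beta|<1\quad\text{for all branches }\beta,
\end{equation}
and such that $\eta=d\log\xi$ over $\DR$.
\end{lemma}
\begin{proof}
The conditions are convex in each fibre. By averaging over stabilisers and using a partition of unity, it suffices to construct $\eta$ near a given point $t$. The forms with residues $x_i$ make up an affine subbundle of $\pi_*\olog$. The inequalities in \eqref{eq:res} are open conditions, since the nodes of nearby fibres continue nodes of $C$ and have the same $w_\beta$.

If $t\in\DR$, extend $d\log\xi$ to a local section of the affine bundle by Tietze's theorem. If $t\notin\DR$, it is enough to satisfy \eqref{eq:res} on $C$ itself. By \textit{iii)} and the max-flow min-cut theorem, there are real numbers $\gamma_\beta\in[-\frac12,\frac12]$, opposite on the two branches of each node, with
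\begin{equation*}
\sum_{\beta\subset C_v}\gamma_\beta=\deg\LL|_{C_v}=-\sum_{p_i\in C_v}x_i-\sum_{\beta\subset C_v}w_\beta\qquad\text{for all }v.
\end{equation*}
The numbers $x_i$ and $w_\beta+\gamma_\beta$ sum to zero on each component. They are therefore the residues of a section of $\olog$ on $C$.
\end{proof}

We fix such an $\eta$. Let $Z\subset\CC$ be its zero set as a section of $\olog$. It is compact, and its fibres $Z_t$ may contain whole components. For $t\in\HH$, the fibre $Z_t$ is the set of critical points over $\C^*$ of the function $\xi$. We say that a point of $Z$ \textit{has level $j$} if $\LL=\pi^*L_j$ near it.

\begin{lemma}\label{lem:zeros}
Let $t\in B$.
\begin{itemize}
\item[\textit{i).}] Every point of $Z_t$ has level $j$ for some $j$, and every $j\in\{1,\dots,r\}$ occurs.
\item[\textit{ii).}] If $t_k\in\M_{g,n}$ tends to $t$, the zeros of $\eta_{t_k}$, repeated with multiplicity, can be numbered $c_1,\dots,c_r$ so that $c_j$ approaches the set of points of level $j$ in $Z_t$.
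\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:res}, $\eta$ has non-zero residue at all markings and vertical nodes, so $Z$ avoids them. Thus $\LL$ is generated by $\tau_v$ at every point of $Z_t\cap C_v$. If $C_v$ is stable, then $\tau_v$ belongs to the list $\tau_1,\dots,\tau_r$, and $Z_t$ meets $C_v$ because $\olog$ has positive degree there. If $Z_t$ meets an unstable component, it contains it. The nodes of that component are then horizontal, so it is on the level of a stable neighbour. This proves \textit{i)}.

The zeros of $\eta_{t_k}$ approach $Z_t$ by compactness. Near a marking or a vertical node, $\eta$ is $dz/z$ times a function close to a non-zero constant. Remove the markings from the fibre over $t_k$ and cut it along the vanishing cycles of the vertical nodes. Each piece degenerates to a subcurve $Y$ lying on one level. By the Poincar\'e-Hopf theorem, the number of zeros in the piece is minus its Euler characteristic, which is $\deg\olog|_Y$. This proves \textit{ii)}.
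\end{proof}

\subsection{Schiffer variations}
Let $C$ be the fibre over $t$, and let $\phi$ be a section of $\LL|_C$ on an open neighbourhood $U$ of $Z_t$. Then $\phi/\eta$ is a section of $\NN$ on $U\setminus Z_t$. The Mayer-Vietoris sequence of the cover $\{U,C\setminus Z_t\}$ turns it into a class
\begin{equation*}
\partial\phi\in H^1(C,\NN)=W_t.
\end{equation*}
This is a twisted form of the classical Schiffer variation. We call $\phi$ \textit{flat} if, near each point of $Z_t$ of level $j$, it is a constant multiple of $\tau_j$.

\begin{lemma}\label{lem:key}
Let $\phi$ be flat and non-zero at some point of $Z_t$.
\begin{itemize}
\item[\textit{i).}] If $\partial\phi=0$, then $t\in\DR$, some trivialisation $\xi$ of $\LL|_C$ agrees with $\phi$ at all points of $Z_t$, and $C$ has no horizontal node.
\item[\textit{ii).}] If $t\in\HH$ and some trivialisation $\xi$ agrees with $\phi$ at all points of $Z_t$, then $\partial\phi=0$.
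\end{itemize}
\end{lemma}
\begin{proof}
We have $\partial\phi=0$ exactly when $\phi/\eta=\zeta+\zeta'$ for sections $\zeta$ on $U$ and $\zeta'$ on $C\setminus Z_t$. In that case $\phi-\eta\zeta$ and $\eta\zeta'$ glue. Hence $\partial\phi=0$ if and only if
\begin{equation}\label{eq:key}
\phi-\xi=\eta\zeta\quad\text{on }U,\qquad\text{for some }\xi\in H^0(C,\LL),\ \zeta\in H^0(U,\NN).
\end{equation}
In the situation of \textit{ii)}, the function $\phi-\xi$ vanishes at each point of $Z_t$ to one order more than $\eta=d\xi/\xi$. So \eqref{eq:key} holds.

Now assume \eqref{eq:key}. Then $\xi=\phi$ on $Z_t$, so $\xi\ne0$ and $t\in\DR$. Thus $C$ is stable and $\eta=d\log\xi$. Call $C_v$ \textit{contracted} if $f_v$ is constant. A contracted component lies in $Z_t$, and $\zeta$ vanishes on it because $\NN$ has negative degree there.

Consider a horizontal node. The residue of $\eta$ there is zero, so the node lies in $Z_t$. Dividing \eqref{eq:key} by the generator $\tau_v$, we obtain near the node
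\begin{equation*}
u-f=\zeta_0\,\frac{df}{f},
\end{equation*}
where the constant $u$ is the non-zero value of $f=\xi/\tau_v$ at the node, and $\zeta_0$ is a section of $\olog^{-1}$. On the two branches we have
\begin{equation*}
\zeta_0=(a+O(z))\,z\partial_z,\qquad\zeta_0=(a'+O(z'))\,z'\partial_{z'},\qquad a+a'=0.
\end{equation*}
If $f-u$ vanishes to finite order $e$ on the first branch, comparing leading terms gives $a/u=-1/e<0$. If the first branch is contracted, then $a=0$. The same alternative holds for $a'$. Since $a+a'=0$, both branches are contracted.

Contracted components contain no vertical nodes either. Their union is therefore disjoint from all other components, among which are those carrying the markings. As $C$ is connected, no component is contracted, and so no node is horizontal.
\end{proof}

\subsection{A degeneracy locus}
Fix $I=\{i_1<\dots<i_s\}$, and put
\begin{equation*}
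E_I=\bigoplus_{m=0}^sL_{i_m+1}=L_1\oplus\bigoplus_{i\in I}L_{i+1},\qquad\qquad\Delta=\bigcap_{i\in I}D_i,
\end{equation*}
with $\Delta=B$ if $I$ is empty. Over $\Delta$, a point of $Z$ cannot have levels in two different blocks. By lemma \ref{lem:zeros}, $Z|_\Delta$ is the disjoint union of the sets $Z^m$ of points with a level in $J_m$. These sets are relatively open, hence also compact. Choose disjoint open neighbourhoods $\UU^m\subset\CC$ of the $Z^m$ on which
\begin{equation}\label{eq:sandwich}
\pi^*L_{i_m+1}\subset\LL\subset\pi^*L_{i_{m+1}}.
\end{equation}
Over some open neighbourhood $V$ of $\Delta$, the set $Z$ is contained in $\bigcup_m\UU^m$.

For $t\in V$ and $\lambda=(\lambda_0,\dots,\lambda_s)\in(E_I)_t$, let $\phi_\lambda$ be the section of $\LL|_C$ that equals, on $\UU^m$, the image of $\lambda_m$ under the first inclusion in \eqref{eq:sandwich}. It is flat. We define
\begin{equation*}
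S:E_I\longrightarrow W,\qquad S(\lambda)=\partial\phi_\lambda.
\end{equation*}
This map is continuous. Indeed, the Serre pairing of $\partial\phi_\lambda$ with $q\in H^0(C,\omega\otimes\NN^{-1})$ is a constant times $\oint q\,\phi_\lambda/\eta$. The integral runs over the boundary of a small neighbourhood of $Z_t$, which consists of circles in the smooth locus avoiding $Z$. These circles can be moved continuously to nearby fibres. After multiplying by a cut-off function and shrinking $V$, we may assume that $S$ is defined on all of $B$ and is given by the above formula on $V$.

Let $P\to B$ be the bundle of lines in $E_I$. It has dimension $N+s$. The restriction of $S$ to the tautological line and the equations of the divisors $D_i$ form a continuous section $\mathfrak s$ of
\begin{equation*}
\mathcal F=\Hom(\OO_P(-1),W)\oplus\bigoplus_{i\in I}\OO(D_i),
\end{equation*}
a bundle of rank $N+s$. The powers of $c_1(\OO_P(1))$ push forward to the graded pieces of $1/c(E_I)$, so
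\begin{equation}\label{eq:push}
\int_Pc_{N+s}(\mathcal F)=\int_Bc_{N-s}(W-E_I)\prod_{i\in I}D_i.
\end{equation}

Let $P^\circ\subset P$ be the open set of points $(t,[\lambda])$ such that $t\in V$, all $\lambda_m$ are non-zero, and $t\notin D_i$ for $i\notin I$. On $P^\circ$ both inclusions in \eqref{eq:sandwich} are equalities, so $\phi_\lambda$ vanishes nowhere on $Z_t$.

\begin{lemma}\label{lem:Sigma}
The zero set $\Sigma$ of $\mathfrak s$ lies in $P^\circ$.
\end{lemma}
\begin{proof}
Let $(t,[\lambda])\in\Sigma$, so that $t\in\Delta$. At a point of level $j\in J_m$, the section $\phi_\lambda$ is non-zero exactly when $\lambda_m\ne0$ and $L_j=L_{i_m+1}$ near $t$. Every level occurs and $\lambda\neq0$, so $\phi_\lambda$ is non-zero somewhere on $Z_t$. By lemma \ref{lem:key} it agrees on $Z_t$ with a trivialisation. It is therefore non-zero at every level, which is the claim.
\end{proof}

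For $s>0$ the set $\Sigma$ lies over the boundary, and we now move it into the interior. On $P^\circ$ we have $\OO(D_{i_m})=\Hom(L_{i_{m-1}+1},L_{i_m+1})$, and this line bundle is trivialised by $\lambda_{m-1}\mapsto\lambda_m$. In this trivialisation the equation of $D_{i_m}$ is a holomorphic function $q_m$. Over $\M_{g,n}$ the $\lambda_m$ are numbers and $q_m=\lambda_{m-1}/\lambda_m$.

Choose a continuous function $\rho$ with compact support in $P^\circ$, equal to $1$ on an open neighbourhood $P'$ of $\Sigma$. Let $\mathfrak s_\epsilon$ be the section obtained from $\mathfrak s$ by replacing each $q_m$ with $q_m-\epsilon\rho$.

\begin{lemma}\label{lem:bijection}
For small $\epsilon>0$, the zeros of $\mathfrak s_\epsilon$ lie over $\M_{g,n}$. They are in bijection with the covers with branch divisor $\sum_mr_m[\epsilon^{s-m}]$, and the bijection preserves automorphism groups.
\end{lemma}
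\begin{proof}
By compactness, for small $\epsilon$ every zero $(t,[\lambda])$ lies in $P'$, and so satisfies $q_m=\epsilon$ for all $m$. Then $t$ lies on none of the divisors $D_1,\dots,D_{r-1}$, so all stable components are on one level. By lemma \ref{lem:key}, we have $t\in\DR$, and the fibre is stable without horizontal nodes. It has no vertical nodes either, so it is smooth.

Normalise $\lambda_m=\epsilon^{s-m}$. The trivialisation in lemma \ref{lem:key} is then a function $f$ with $\dv f=\sum x_ip_i$, whose critical points in $\UU^m$ all have value $\epsilon^{s-m}$. The zeros of $\mathfrak s_\epsilon$ approach $\Sigma$ as $\epsilon\to0$. By lemma \ref{lem:zeros}, for small $\epsilon$ there are therefore $r_m$ such critical points, counted with multiplicity. Hence $f$ has the stated branch divisor.

Conversely, take $\epsilon_k\to0$ and covers $f_k$ with branch divisor $\sum_mr_m[\epsilon_k^{s-m}]$, with source curves $t_k\in\HH$. We show that, along a subsequence, they arise from zeros of $\mathfrak s_{\epsilon_k}$. This proves that all covers arise once $\epsilon$ is small.

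We may assume $t_k\to t\in\DR$. Choose a continuous family of trivialisations $\xi$ on $\DR$ near $t$, and write $f_k=\kappa_k\xi_{t_k}$ with $\kappa_k\in\C^*$. Number the critical points as in lemma \ref{lem:zeros}. Since $\xi/\tau_j$ is a unit near the points of level $j$, the quantities
\begin{equation*}
\big|f_k(c_j)\big|\,\big/\,\big|\kappa_k\tau_j(t_k)\big|
\end{equation*}
stay bounded away from $0$ and $\infty$. So the ratio $f_k(c_i)/f_k(c_{i+1})$ tends to zero if $t\in D_i$, and stays bounded away from $0$ and $\infty$ otherwise. As this ratio is a power of $\epsilon_k$, in the second case it equals $1$ for large $k$. Comparing with the branch divisor, we find that $t\in D_i$ exactly for $i\in I$, and that $f_k=\epsilon_k^{s-m}$ at the critical points in $\UU^m$.

By lemma \ref{lem:key}, $S$ vanishes at the points $(t_k,[\epsilon_k^s:\dots:\epsilon_k:1])$ for large $k$. Their limit points lie over $\Delta$, hence in $\Sigma$. So for large $k$ they lie in $P'$, and they are zeros of $\mathfrak s_{\epsilon_k}$.

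Finally, a marked curve determines $f$ up to a scalar, and the scalar is fixed because $1$ is the only branch point of largest modulus in $\C^*$. This gives injectivity, and shows that every automorphism of the marked curve preserves $f$.
\end{proof}

\begin{lemma}\label{lem:index}
Every zero of $\mathfrak s_\epsilon$ has local index $+1$.
\end{lemma}
\begin{proof}
Consider the zero given by a cover $f$ with source $C$. Give $\HH$ its scheme structure as the preimage of the zero section under the Abel-Jacobi map. Then $d\log\xi$ is a holomorphic section over $\HH$ of the affine bundle of forms with residues $x_i$. Extend it to a holomorphic section $\eta'$ near $[C]\in\M_{g,n}$, and deform $\eta$ linearly to $\eta'$. Throughout the deformation, the criterion \eqref{eq:key} forces the zeros of $S$ in $P^\circ$ to lie over $\HH$, where nothing changes. The index is therefore unchanged, and we may assume that $\eta$ is holomorphic.

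Now $Z$ is a relative Cartier divisor, and $\partial$ is the connecting map of
\begin{equation*}
0\longrightarrow\NN\xrightarrow{\ \eta\ }\LL\longrightarrow\LL|_Z\longrightarrow0.
\end{equation*}
So $\mathfrak s_\epsilon$ is holomorphic near the zero, and it suffices to show that its derivative is injective. The $q_m$ are coordinates on the fibres of $P$. A vector in the kernel is thus a first-order deformation $\tilde C$ of the marked curve, over $\C[\varepsilon]/(\varepsilon^2)$, along which $\partial\phi_\lambda=0$ for constant $\lambda$. By the exact sequence, $f$ extends to a trivialisation $\tilde f$ of $\LL$ on $\tilde C$ that equals $\lambda_m$ on the scheme $Z\cap\UU^m$. In particular the deformation factors through $\HH$, so $\eta=d\tilde f/\tilde f$ on $\tilde C$.

At a critical point of local degree $e$ and value $u$, we can choose a coordinate on $\tilde C$ with
\begin{equation*}
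\tilde f-u=z^e+\varepsilon\sum_{i=0}^{e-2}a_iz^i.
\end{equation*}
This function lies in the ideal of $Z$, which is generated by $\partial_z\tilde f$. Hence so does
\begin{equation*}
\tilde f-u-\frac ze\,\partial_z\tilde f=\varepsilon\sum_{i=0}^{e-2}\Big(1-\frac ie\Big)a_iz^i.
\end{equation*}
The quotient by this ideal is free with basis $1,z,\dots,z^{e-2}$, so all $a_i$ vanish. Thus $(\tilde C,\tilde f)$ is a trivial deformation of $(C,f)$ near each critical point. The same holds at $p_i$, using an $x_i$-th root of $\tilde f$ as coordinate, and at all other points, using $\tilde f$ itself. Two local trivialisations differ by a vector field annihilating $f$, which must be zero. So they glue, and the deformation is trivial.
\end{proof}

\subsection{Counting the zeros}
\begin{proposition}\label{prop:porteous}
For every $I\subset\{1,\dots,r-1\}$ we have
\begin{equation*}
H_I=\int_Bc_{N-|I|}(W-E_I)\prod_{i\in I}D_i=\int_B\frac{c(W)}{1+\ell_1}\prod_{i\in I}\frac{D_i}{1+\ell_{i+1}}.
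\end{equation*}
\end{proposition}
\begin{proof}
The Euler number of $\mathcal F$ is the sum, over the zeros of $\mathfrak s_\epsilon$, of the local index divided by the order of the automorphism group. By lemmas \ref{lem:bijection} and \ref{lem:index}, this sum is $H_I$. Now apply \eqref{eq:push}.
\end{proof}

\section{The Chern number formula}
\label{sec:elsv}
We now pass from prescribed branch divisors to prescribed ascents. Under this passage the branch divisors disappear from the integrand, and a single Chern class remains.

\begin{theorem}\label{thm:main}
Let $g\ge0$, and let $\mu,\nu$ be partitions of $d>0$ with $r=2g-2+\ell(\mu)+\ell(\nu)\ge1$. For every model and every $T\subset\{1,\dots,r-1\}$,
\begin{equation}\label{eq:main}
h^T_{g;\mu,\nu}=(-1)^{|T|}\int_Bc_{3g-3+n}\Big(W-L_1+\sum_{i\in T}(L_i-L_{i+1})\Big).
\end{equation}
\end{theorem}
\begin{proof}
Since $D_i=\ell_{i+1}-\ell_i$, we have
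\begin{equation}\label{eq:telescope}
\frac{1+\ell_i}{1+\ell_{i+1}}=1-\frac{D_i}{1+\ell_{i+1}}.
\end{equation}
The total Chern class of the virtual bundle in \eqref{eq:main} is therefore
\begin{equation*}
\frac{c(W)}{1+\ell_1}\prod_{i\in T}\frac{1+\ell_i}{1+\ell_{i+1}}=\sum_{I\subset T}(-1)^{|I|}\,\frac{c(W)}{1+\ell_1}\prod_{i\in I}\frac{D_i}{1+\ell_{i+1}}.
\end{equation*}
By proposition \ref{prop:porteous}, its integral is $\sum_{I\subset T}(-1)^{|I|}H_I$. By lemma \ref{lem:jucys} and M\"obius inversion, this equals $(-1)^{|T|}h^T_{g;\mu,\nu}$.
\end{proof}

For $T=\{1,\dots,j-1\}$ the virtual bundle is $W-L_j$, and $c_N(W-L_j)$ is the top Chern class of the vector bundle $W\otimes L_j^{-1}$. The words $b_1\le\dots\le b_j>\dots>b_r$ with this ascent set are enumerated by a hook Schur function. By inclusion-exclusion,
\begin{equation}\label{eq:hook}
(-1)^{j-1}s_{(j,1^{r-j})}=\sum_{I\subset\{1,\dots,j-1\}}(-1)^{|I|}\,e_{r_0}\cdots e_{r_{|I|}},
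\end{equation}
where the $r_m$ are the block sizes of $I$. With \eqref{eq:hF} we obtain the following.

\begin{corollary}\label{cor:euler}
For $j=1,\dots,r$ we have
\begin{equation*}
\int_Bc_{\mathrm{top}}(W\otimes L_j^{-1})=(-1)^{j-1}\,h\big(s_{(j,1^{r-j})}\big).
\end{equation*}
In particular,
\begin{equation*}
h^{\le}_{g;\mu,\nu}=(-1)^{n-1}\int_Bc_{\mathrm{top}}(W\otimes L_r^{-1}),\qquad\qquad h^{<}_{g;\mu,\nu}=\int_Bc_{\mathrm{top}}(W\otimes L_1^{-1}).
\end{equation*}
\end{corollary}

\begin{remark}
The theorem shows that these Chern numbers do not depend on the model, and in particular not on the stability condition. The integrands are accessible through Grothendieck-Riemann-Roch, since $W=-R\pi_*\NN$ in $K$-theory.
\end{remark}

\subsection{Comparison with the formulas of \cite{MV} and \cite{CMR}}
Over $\M_{g,n}$ the bundles $W\otimes L_j^{-1}$ all coincide with the dual of the bundle considered in \cite{MV}. They differ only in their extension to the boundary. The extension normalised at the first tropical branch point gives the strictly monotone numbers, as predicted there. The one normalised at the last gives the coefficients of the Harish-Chandra-Itzykson-Zuber integral.

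Summing \eqref{eq:main} over all $T$ amounts to taking $I=\{1,\dots,r-1\}$ in proposition \ref{prop:porteous}. The classical double Hurwitz number is thus
\begin{equation*}
\int_BD_1\cdots D_{r-1}\cdot c_g(W-L_1-\dots-L_r).
\end{equation*}
This has the shape of \cite[Theorem A]{CMR}, with a Chern class of degree $g$ in place of the logarithmic double ramification cycle.

\begin{example}[For $(g,\mu,\nu)=(0,(3,1),(3,1))$]
Take $B=\Mbar_{0,4}$, place the markings at $0,t,\infty,1$, and let $\LL$ be generated by $f=z^3(z-t)/(z-1)$. Then $W$ is the logarithmic tangent bundle, of degree $-1$. The orders of $f$ along the two components of the fibres over $t=0,1,\infty$ are $(4,0)$, $(0,0)$ and $(-1,-3)$. Hence $\deg L_1=-3$ and $\deg L_2=3$, and corollary \ref{cor:euler} gives
\begin{equation*}
h^{<}=-1+3=2,\qquad\qquad h^{\le}=-(-1-3)=4.
\end{equation*}
The second value is the one found in \cite{HL} from three tropical covers.
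\end{example}

\begin{example}[For $(g,\mu,\nu)=(1,(2),(2))$]
The bundle $\OO(2p_2-2p_1)$ on $\Mbar_{1,2}$ violates condition \textit{iii)} at one point only. This is the curve $C_1\cup C_2$ with two nodes and $p_i\in C_i$, which has two automorphisms. Let $B$ be the blow-up of this point. Its exceptional divisor $R$ satisfies $R^2=-\frac12$. We obtain a model by blowing up the family of curves along the copies of $C_1$ over $R$, and twisting by minus the resulting Cartier divisor. Then $\ell_1=-R$ and $\ell_2=0$.

Let $W^0$ be the virtual bundle on $\Mbar_{1,2}$ defined like $W$, but without the twist. The untwisted bundle $\NN$ has degree $-3$ on $C_1$, so $W=W^0-2\,\OO_R$ at the level of rational Chern classes. That is, $c(W)=c(W^0)(1-R)^2$. The dual of $W^0$ is $R\pi_*\omega^2(3p_1-p_2)$, whose total Chern class is
\begin{equation*}
c(\Omega^{\log})\,\frac{1-\psi_1}{(1+\psi_2)(1+2\psi_2)},
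\end{equation*}
where $\Omega^{\log}$ is the logarithmic cotangent bundle of $\Mbar_{1,2}$. We have $\int c_2(\Omega^{\log})=\frac1{12}$, $\int c_1(\Omega^{\log})\psi_i=\frac18$ and $\int\psi_i\psi_j=\frac1{24}$. Hence $\int c_2(W^0)=\frac1{12}-\frac48+\frac{10}{24}=0$, and
\begin{equation*}
h^{<}=\int_Bc(W^0)(1-R)=0,\qquad\qquad h^{\le}=-\int_Bc(W^0)(1-R)^2=\frac12.
\end{equation*}
This is correct: there is exactly one factorisation in $S_2$, and it is monotone but not strictly monotone.
\end{example}

\section{Chern classes and tropical covers}
\label{sec:trop}
We finish by identifying the tropical counts of \cite{HL} with intersection numbers on $B$. Put $\mathcal S(z)=\sinh(z/2)/(z/2)$, and fix $I$ with blocks $J_0,\dots,J_s$.

Consider the connected tropical covers of the line of genus $g$ with labelled ends of weights $\mu$ and $\nu$, whose vertices $v_0,\dots,v_s$ lie over fixed ordered points and satisfy $\val(v_m)+2g(v_m)-2=r_m$. Their weighted count is
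\begin{equation*}
H_I^{\mathrm{trop}}=\sum_\Gamma\frac1{|\Aut(\Gamma)|}\prod_{e\text{ bounded}}\omega_e\ \prod_{m=0}^s(r_m-1)!\,[z^{2g(v_m)}]\frac{\prod_{e\ni v_m}\mathcal S(\omega_ez)}{\mathcal S(z)^2},
\end{equation*}
where $\omega_e$ is the weight of the edge $e$. Let $\mathsf p_k$ denote the $k$-th power sum. Hahn and Lewanski show in \cite[Section 3 and proof of Theorem 4.1]{HL} that
\begin{equation}\label{eq:HL}
H_I^{\mathrm{trop}}=h\Big(\prod_{m=0}^s\frac{\mathsf p_{r_m}}{r_m}\Big).
\end{equation}
Here we have summed their vertex multiplicity over the ways of splitting $g(v_m)$ into two parts. Their formulas for $h^{\le}$ and $h^<$ follow from \eqref{eq:HL} by Newton's identities.

\begin{theorem}\label{thm:trop}
For every $I$ we have
\begin{equation*}
H_I^{\mathrm{trop}}=\int_Bc(W)\prod_{i\in I}D_i\ \prod_{m=0}^s\bigg(\frac{(-1)^{r_m-1}}{r_m}\sum_{j\in J_m}\frac1{1+\ell_j}\bigg).
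\end{equation*}
\end{theorem}
\begin{proof}
Choose an element $j_m=i_m+k_m$ of each block. By \eqref{eq:telescope},
\begin{equation*}
\frac1{1+\ell_{j_m}}=\frac1{1+\ell_{i_m+1}}\prod_{i_m<i<j_m}\Big(1-\frac{D_i}{1+\ell_{i+1}}\Big).
\end{equation*}
Expand these products, apply proposition \ref{prop:porteous} to each term, and use \eqref{eq:hook} in each block. This gives
\begin{equation*}
\int_Bc(W)\prod_{i\in I}D_i\prod_{m=0}^s\frac1{1+\ell_{j_m}}=h\Big(\prod_{m=0}^s(-1)^{k_m-1}s_{(k_m,1^{r_m-k_m})}\Big).
\end{equation*}
Now sum over the $k_m$. The Murnaghan-Nakayama rule gives $\sum_{k=1}^a(-1)^{k-1}s_{(k,1^{a-k})}=(-1)^{a-1}\mathsf p_a$, and we conclude by \eqref{eq:HL}.
\end{proof}

For empty $I$ there is a single tropical cover, with one vertex. Its multiplicity is therefore, up to sign, an average of Euler numbers.

\begin{corollary}
The double ramification locus $\HH\subset\M_{g,n}$ has orbifold Euler characteristic
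\begin{equation}\label{eq:chi}
\chi(\HH)=\frac1r\sum_{j=1}^r\int_Bc_{\mathrm{top}}(W\otimes L_j^{-1})=(-1)^{r-1}(r-1)!\,[z^{2g}]\frac{\prod_{i=1}^n\mathcal S(x_iz)}{\mathcal S(z)^2}.
\end{equation}
\end{corollary}
\begin{proof}
The second equality is theorem \ref{thm:trop} for empty $I$. For the first, stratify $\HH$ by the number $s+1$ of distinct branch points in $\C^*$. After ordering these points, the stratum becomes a covering of $\M_{0,s+3}$ of degree $\sum_{|I|=s}H_I$. As $\chi(\M_{0,s+3})=(-1)^ss!$, we get
\begin{equation*}
\chi(\HH)=\sum_I\frac{(-1)^{|I|}}{|I|+1}H_I=h\Big([u^r]\log\sum_ke_ku^k\Big)=\frac{(-1)^{r-1}}r\,h(\mathsf p_r).
\end{equation*}
By \eqref{eq:HL}, this is the right-hand side of \eqref{eq:chi}.
\end{proof}

\begin{remark}
The computation of Euler characteristics by this stratification is not new, see \cite{BN} and \cite{CGMSS}. Our contribution to \eqref{eq:chi} is the middle term. If one sets all $x_i=0$, then $W$ becomes the logarithmic tangent bundle of $\Mbar_{g,n}$, the $L_j$ become trivial, and \eqref{eq:chi} turns into the Harer-Zagier formula for $\chi(\M_{g,n})$ \cite{HZ}.
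\end{remark}

\end{document}
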